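\documentclass[a4paper]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb}
\usepackage{booktabs}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\St}{\mathrm{St}}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}
\title[Torsion and root numbers]{Elliptic curves with prescribed torsion group and prescribed root number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G05, 11G40}

\begin{abstract}
Let $K$ be a number field and $T$ one of the fifteen groups in Mazur's theorem. We prove that each root number occurs for infinitely many elliptic curves over $K$ whose torsion contains $T$. We also prove that $\gg H^{1/48}$ elliptic curves over $\Q$ of height at most $H$ have torsion group $\Z/2\Z\times\Z/6\Z$, analytic rank at least $3$ and Selmer corank at least $3$. The heuristic of Park, Poonen, Voight and Wood allows only $H^{o(1)}$ such curves.

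Earlier results on root numbers in these families depend on cases of Chowla's conjecture. We use instead an algebraic identity, obtained from the amenability of the affine group and the irreducibility of the Steinberg representation.
\end{abstract}

\maketitle

\section{Introduction}

The root number $W(E)=\pm1$ of an elliptic curve is expected to be $(-1)^{\operatorname{rank}E}$. In a family with multiplicative fibres it depends on the parity of the number of prime factors of a polynomial value. There are two ways to show that such a parity changes.

a) One can prove a case of Chowla's conjecture. Helfgott \cite{He} and Desjardins \cite{De} reduce the variation of the root number over $\Q$ to that conjecture and to a squarefree sieve. The required cancellation is known for binary forms of degree at most $3$ (see \cite{He}) and for products of linear forms \cite{GTZ}. For linear forms together with one quadratic form see \cite{FH} and \cite{AW}.

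b) One can find a multiplicative identity among the values of the polynomial. This has been done for special polynomials, see \cite{CFMRS} and \cite{Te}.

When the torsion group is prescribed, the polynomial is the one that defines the cusps of the modular curve. For $\Z/10\Z$, $\Z/12\Z$ and $\Z/2\Z\times\Z/8\Z$ it has two or three quadratic factors. For $\Z/7\Z$ and $\Z/9\Z$ it has a cubic factor besides the linear ones. The results quoted above do not cover these five groups, even over $\Q$. We follow the second way, and we show that a suitable identity exists for every torsion group and every number field.

By the height of an elliptic curve over $\Q$ we mean $\max(|A|^3,B^2)$, where $y^2=x^3+Ax+B$ is its minimal short model.

\begin{theo}\label{main}
Let $K$ be a number field, $T$ one of the fifteen groups in Mazur's theorem, and $\epsilon=\pm1$. There are elliptic curves $E/K$, with infinitely many $j$-invariants, such that $E(K)$ contains $T$ and $W(E)=\epsilon$.

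Let $K=\Q$ and $|T|\ge5$, and consider the curves of height at most $H$ with torsion group exactly $T$. The number with root number $\epsilon$ is $\gg H^{1/24}$ for $T=\Z/7\Z$ and $\gg H^{1/36}$ for $T=\Z/9\Z$. For the other eight groups it is a positive proportion of the total.
\end{theo}

We call an elliptic curve over $K(t)$ \emph{semistable} if all its bad fibres, including the one at infinity, are multiplicative. Its \emph{bad points} are the closed points of $\PP^1_K$ below these fibres. Except for $\Z/9\Z$, which needs one more identity, Theorem \ref{main} comes from the following result.

\begin{theo}\label{general}
Let $E/K(t)$ be semistable, with at least one bad point of degree $1$. Suppose that one of the following holds.
\begin{enumerate}
\item[(i)] All bad points have degree at most $2$.
\item[(ii)] One bad point has degree $3$ and the others have degree $1$.
\end{enumerate}
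Then each root number is taken by $E_t$ for infinitely many $t\in K$. For $K=\Q$, the number of such $t$ of height at most $X$ is $\gg X^2$ in case {\rm(i)} and $\gg X$ in case {\rm(ii)}.
\end{theo}

For the torsion groups $\Z/8\Z$ and $\Z/2\Z\times\Z/6\Z$, Dujella and Peral \cite{DP1} constructed families of rank $2$ over $\Q(u)$ and infinitely many curves of rank at least $3$. The latter are parametrized by an elliptic curve, so their number grows only like a power of $\log H$. For these two groups the heuristic of Park, Poonen, Voight and Wood \cite{PPVW} gives $H^{1/24+o(1)}$ curves of rank at least $2$ and $H^{o(1)}$ curves of rank at least $3$. Dujella, Kazalicki and Peral \cite{DKP} observed that varying root numbers in families of high rank would put the heuristic in conflict with the parity conjecture, and they studied this numerically. We prove that there is such a conflict.

Let $N_{T,r}(H)$ be the number of elliptic curves over $\Q$ of height at most $H$ that have torsion group $T$, analytic rank at least $r$, and $p^\infty$-Selmer corank at least $r$ for every prime $p$.

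\begin{theo}\label{high}
For large $H$ we have
\[
N_{\Z/8\Z,\,2}(H)\gg H^{1/24},\qquad
N_{\Z/2\Z\times\Z/6\Z,\,2}(H)\gg H^{1/24}
\]
and
\[
N_{\Z/2\Z\times\Z/6\Z,\,3}(H)\gg H^{1/48}.
\]
\end{theo}

The first two bounds reach the predicted exponent and the third exceeds it. All three theorems are unconditional. However, we construct no new rational points. To read the theorems as statements on Mordell--Weil ranks one needs the parity conjecture, and the rank records of \cite{DP1} are not improved here.

Section 2 gives the models and reduces the problem to an identity between divisors. Section 3 proves the identity for bad points of degree at most $2$, and Section 4 treats the cubic points. Section 5 contains the curves of high analytic rank.

\section{Torsion groups and root numbers}

\subsection{The models}\label{models}
Every group in Mazur's list is contained in one of the ten groups of order at least $5$ in that list. For the cyclic ones we take Kubert's parametrizations of the Tate normal form \cite{Ku}. For the other three we take
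\begin{align*}
\Z/2\Z\times\Z/4\Z:&\quad y^2=x(x+1)(x+t^2),\\
\Z/2\Z\times\Z/6\Z:&\quad y^2=x\bigl(x-(t-1)^3(t+3)\bigr)\bigl(x-(t+1)^3(t-3)\bigr),\\
\Z/2\Z\times\Z/8\Z:&\quad y^2=x(x+16t^4)\bigl(x+(t^2-1)^4\bigr).
\end{align*}
All ten curves are semistable. The table lists the minimal discriminant, up to a constant, and the fibre at $t=\infty$.

\begin{center}
\small
\begin{tabular}{lll}
\toprule
$T$ & discriminant & $\infty$\\
\midrule
$\Z/5\Z$ & $t^5(t^2-11t-1)$ & $I_5$\\
$\Z/6\Z$ & $t^6(t+1)^3(9t+1)$ & $I_2$\\
$\Z/7\Z$ & $t^7(t-1)^7(t^3-8t^2+5t+1)$ & $I_7$\\
$\Z/8\Z$ & $t^8(t-1)^8(2t-1)^4(8t^2-8t+1)$ & $I_2$\\
$\Z/9\Z$ & $t^9(t-1)^9(t^2-t+1)^3(t^3-6t^2+3t+1)$ & $I_9$\\
$\Z/10\Z$ & $t^{10}(t-1)^{10}(2t-1)^5(t^2-3t+1)^2(4t^2-2t-1)$ & $I_5$\\
$\Z/12\Z$ & $t^{12}(t-1)^{12}(2t-1)^6(3t^2-3t+1)^4$ & $I_2$\\
 & \qquad$\times(2t^2-2t+1)^3(6t^2-6t+1)$ & \\
$\Z/2\Z\times\Z/4\Z$ & $t^4(t^2-1)^2$ & $I_4$\\
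$\Z/2\Z\times\Z/6\Z$ & $t^2(t^2-1)^6(t^2-9)^2$ & $I_6$\\
$\Z/2\Z\times\Z/8\Z$ & $t^8(t^2-1)^8(t^2+1)^4(t^2+2t-1)^2(t^2-2t-1)^2$ & $I_8$\\
\bottomrule
\end{tabular}
\end{center}

\subsection{Marked divisors}
Fix a number field $K$. For a closed point $P$ of $\PP^1_K$ with residue field $K(P)$, put
\[
\Lambda_P=\Z/2\Z\times K(P)^\times/K(P)^{\times2}.
\]
A \emph{marked divisor} is a finite sum $D=\sum\lambda_P[P]$ with marks $\lambda_P\in\Lambda_P$. Marked divisors form a vector space over $\F_2$. For a non-constant $\varphi\in K(s)$ we define a linear map $\varphi^*$ by
\[
\varphi^*(\lambda[P])=\sum_{\varphi(Q)=P}\lambda_Q[Q],
\]
where $\lambda_Q$ is the image of $\lambda$ under $K(P)\subset K(Q)$. Ramification indices are not counted. Clearly $(\varphi\circ\psi)^*=\psi^*\varphi^*$.

A marked divisor defines a sign. Write $\lambda_P=(e_P,\delta_P)$. Let $S$ be a finite set of places containing the infinite places and those above $2$. We take $S$ so large that the $\delta_P$ are $S$-units, and that the closures $\overline P$ in $\PP^1_{\mathcal O_{K,S}}$ of the points of $D$ are disjoint and \'etale over $\mathcal O_{K,S}$.

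Let $t\in\PP^1(K)$ be outside the support of $D$, and let $\p\notin S$. If the reduction of $t$ modulo $\p$ lies on some $\overline P$, it determines a prime $\mathfrak P$ of $K(P)$ of degree one over $\p$, and we put
\[
\sigma_\p(D,t)=(-1)^{e_P}\Bigl(\frac{\delta_P}{\mathfrak P}\Bigr).
\]
Otherwise we put $\sigma_\p(D,t)=1$. Finally, $\sigma_S(D,t)=\prod_{\p\notin S}\sigma_\p(D,t)$.

If $S$ is large enough in terms of $D$, $D'$ and $\varphi$, then
\begin{equation}\label{funct}
\sigma_S(D+D',t)=\sigma_S(D,t)\,\sigma_S(D',t),\qquad
\sigma_S(\varphi^*D,s)=\sigma_S(D,\varphi(s))
\end{equation}
whenever the right-hand sides are defined. Both formulas hold prime by prime, and the first is clear. For the second, take $S$ such that $\varphi$ extends to a finite endomorphism of $\PP^1_{\mathcal O_{K,S}}$. Then $\varphi^{-1}(\overline P)$ is, as a set, the union of the $\overline Q$ with $\varphi(Q)=P$. Moreover, the prime of $K(Q)$ determined by $s$ lies over the prime of $K(P)$ determined by $\varphi(s)$, with the same residue field.

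\subsection{The root number of a fibre}
Recall that $W(E)=\prod_vW_v(E)$. The local factor is $-1$ at infinite places and at places of split multiplicative reduction. It is $+1$ at places of good or non-split multiplicative reduction. At every place it is a locally constant function of the coefficients of a non-singular Weierstrass equation. For these facts see \cite{DD2}.

Let $E/K(t)$ be semistable. For a bad point $P$, let $K(P)(\sqrt{\delta_P})$ be the field of definition of the two tangents at the node of the fibre. We put
\[
D_E=\sum_{P\text{ bad}}(1,\delta_P)[P].
\]
The curve has a model $y^2=x^3+Ax+B$, where $A$ and $B$ are coprime binary forms of degrees $4\chi$ and $6\chi$ for some $\chi$. The class $\delta_P$ is that of $6B(P)$.

Take $S$ so large that $A$ and $B$ are $S$-integral, that $6\operatorname{Res}(A,B)$ is an $S$-unit, and that the discriminant vanishes only on the $\overline P$. For $\p\notin S$, the fibre $E_t$ has multiplicative reduction if $t$ reduces to a point of some $\overline P$, and good reduction otherwise. In the first case the reduction is split exactly when $\delta_P$ is a square modulo $\mathfrak P$. Hence
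\begin{equation}\label{root}
W(E_t)=\sigma_S(D_E,t)\prod_{v\in S}W_v(E_t).
\end{equation}

\subsection{A criterion for variation}
We say that $D$ \emph{has an identity of degree $d$} if there are non-constant $\varphi_1,\dots,\varphi_n\in K(s)$ of degree at most $d$ such that
\begin{equation}\label{identity}
\varphi_1^*D+\dots+\varphi_n^*D=\lambda[0]+\lambda[\infty]\qquad\text{for some }\lambda\neq0.
\end{equation}

\begin{prop}\label{criterion}
If $D_E$ has an identity of degree $d$, then each root number is taken by $E_t$ for infinitely many $t\in K$. For $K=\Q$, it is taken for $\gg X^{2/d}$ values of $t$ of height at most $X$.
\end{prop}

\begin{proof}
Write $\lambda=(e,\delta)$. By \eqref{funct}, \eqref{root} and \eqref{identity}, there is a finite set $S$ such that
\begin{equation}\label{product}
\prod_{i=1}^nW(E_{\varphi_i(s)})
=\prod_{i=1}^n\prod_{v\in S}W_v(E_{\varphi_i(s)})\cdot
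\prod_{\substack{\mathfrak q\notin S\\ v_{\mathfrak q}(s)\neq0}}(-1)^e\Bigl(\frac{\delta}{\mathfrak q}\Bigr)
\end{equation}
for all $s\in K^\times$ for which no $\varphi_i(s)$ is a bad point. Fix one such $s_0$. For each finite $v\in S$ choose an open subgroup $U_v\subset\mathcal O_v^\times$ such that, for $s\in s_0U_v$, every $E_{\varphi_i(s)}$ is smooth and has constant local root number.

Since $\lambda\ne0$, there is a prime $\p\notin S$ with $(-1)^e(\delta/\p)=-1$. Some positive power of $\p$ has a generator $\pi$ that lies in all the $U_v$.

Let $s\in K^\times$ satisfy $v_\p(s)=0$ and $s\in s_0U_v$ for all finite $v\in S$. Replace $s$ by $\pi s$ in \eqref{product}. The factors at $S$ do not change, and the last product gains the factor $-1$ at $\p$. Therefore
\[
\prod_{i=1}^nW(E_{\varphi_i(s)})\,W(E_{\varphi_i(\pi s)})=-1.
\]
This is a product of an even number of signs, so both signs occur in it.

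There are infinitely many admissible $s$, and a given $t$ arises from at most $2nd$ of them. This proves the first claim. For $K=\Q$ there are $\gg Y^2$ admissible $s$ of height at most $Y$, and the corresponding $t$ have height $\ll Y^d$. This proves the second.
\end{proof}

\section{Bad points of degree at most $2$}

The group $G=\mathrm{PGL}_2(K)$ acts on marked divisors by $gD=(g^{-1})^*D$. Thus $D$ has an identity of degree $1$ exactly when the $\F_2[G]$-module generated by $D$ contains some $\lambda[0]+\lambda[\infty]$ with $\lambda\neq0$.

\begin{prop}\label{quadratic}
Let $D$ be a marked divisor whose support consists of points of degree at most $2$ and contains a point of degree $1$. Then $D$ has an identity of degree $1$.
\end{prop}

The proof takes up the next two subsections.

\subsection{Removing the quadratic points}
We show that some sum of translates of $D$ is non-zero and supported on rational points. The idea is to find many translates that share few quadratic points, while each has a rational point of its own.

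We may assume that $\infty$ is not in the support. Let $P_0,\dots,P_l\in K$ be the rational points of $D$. Let its quadratic part be $\sum_{j=1}^k\lambda_j[\theta_j]$, where $\theta_j$ is a root of the monic irreducible quadratic $q_j$ and the $q_j$ are distinct. We may assume $k\ge1$, and we put $m=2k+1$.

Let $F$ be the field obtained by adjoining to $K$ independent variables $a_i,d_i,\tau_i$ for $0\le i\le m$. Consider the generic M\"obius maps
\[
h_i(z)=a_i+\frac{d_i}{\tau_i-z}.
\]
At $\theta_j$, the map $h_i$ takes the same value as the affine map
\[
c_{ij}(z)=a_i+\frac{d_i\,(z+\tau_i-\operatorname{Tr}\theta_j)}{q_j(\tau_i)},
\]
which has coefficients in $F$. Put $b_{ij}=c_{ij}c_{0j}^{-1}$ for $1\le i\le m$ and $1\le j\le k$. Then
\begin{equation}\label{share}
h_i(\theta_j)=b_{ij}h_0(\theta_j).
\end{equation}
Let $\Gamma$ be the group of affine maps over $F$ generated by the $b_{ij}$.

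\smallskip
\emph{Claim. Let $b\in\Gamma$ and $1\le i,i'\le m$. If $bh_i(P_0)=h_{i'}(P_r)$, then $i'=i$, $r=0$ and $b=1$.}
\smallskip

Let $\nu$ be the valuation of $F$ given by the order of vanishing along $\tau_i=P_0$. Since $q_j(P_0)\neq0$ for all $j$, every element of $\Gamma$ has the form $z\mapsto xz+y$ with $\nu(x)=0$ and $\nu(y)\ge0$. We have $\nu(h_i(P_0))=-1$, whereas $\nu(h_{i'}(P_r))\ge0$ for $(i',r)\neq(i,0)$. So $(i',r)=(i,0)$.

Write $b(z)=xz+y$. Then $(x-1)h_i(P_0)=-y$, so $\nu(x-1)>0$. This means that $x$ becomes $1$ when we set $\tau_i=P_0$. On the other hand, $x$ is a product of powers of the slopes of the generators:
\[
x=\prod_{u=1}^m\prod_{j=1}^k\Bigl(\frac{d_u\,q_j(\tau_0)}{d_0\,q_j(\tau_u)}\Bigr)^{n_{uj}},\qquad n_{uj}\in\Z.
\]
After setting $\tau_i=P_0$, the polynomials $q_j(\tau_u)$ with $0\le u\le m$ and $u\ne i$ remain distinct and irreducible. Those with $u\neq0$ give $n_{uj}=0$ for $u\neq i$. Those with $u=0$ then give $n_{ij}=0$. Hence $x=1$ and $y=0$, and the claim is proved.

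The group $\Gamma$ is solvable, hence amenable. By F\o lner's criterion \cite{Fo} there is a finite non-empty set $\Phi\subset\Gamma$ with $|\Phi b_{ij}\setminus\Phi|\le|\Phi|/(mk)$ for all $i,j$. Thus
\[
\Psi=\bigcup_{i,j}\Phi b_{ij}\qquad\text{satisfies}\qquad|\Psi|\le2|\Phi|.
\]
By the claim, for $b,b'\in\Phi$ and $1\le i,i'\le m$ we have
\begin{equation}\label{distinct}
bh_i(P_0)\neq b'h_{i'}(P_r)\qquad\text{unless }(b',i',r)=(b,i,0).
\end{equation}

Now give the variables values in $K$ such that the $h_i$, the $c_{ij}$ and the elements of $\Phi\cup\Psi$ remain defined and invertible, and such that \eqref{distinct} still holds. This is possible because only finitely many non-zero polynomials must be non-zero at the chosen point. The relations \eqref{share} persist. We keep $\Phi$ and $\Psi$ as index sets.

Consider the $m|\Phi|$ translates $bh_iD$ with $b\in\Phi$ and $1\le i\le m$. Two elements of $G$ that take the same value at $\theta_j$ have the same effect on $\lambda_j[\theta_j]$. By \eqref{share}, the quadratic part of $bh_iD$ is therefore
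\[
\sum_{j=1}^k bb_{ij}h_0\bigl(\lambda_j[\theta_j]\bigr).
\]
It lies in the span of the vectors $\psi h_0(\lambda_j[\theta_j])$ with $\psi\in\Psi$ and $1\le j\le k$. This span has dimension at most $2k|\Phi|<m|\Phi|$. So there is a non-empty set $I$ of pairs $(b,i)$ for which
\[
D'=\sum_{(b,i)\in I}bh_iD
\]
has no quadratic part. If $(b,i)\in I$, then by \eqref{distinct} the point $bh_i(P_0)$ occurs in exactly one summand. Hence $D'\neq0$.

\subsection{Reducing to two rational points}
Let $\Lambda=\Z/2\Z\times K^\times/K^{\times2}$. The marked divisors supported on rational points form the module $\F_2[\PP^1(K)]\otimes\Lambda$, where $G$ acts trivially on $\Lambda$. Let $\St\subset\F_2[\PP^1(K)]$ be the submodule of sums of an even number of points. It is the Steinberg representation of $G$ over $\F_2$.

Putman and Snowden \cite{PS} proved that the Steinberg representation of a connected reductive group over an infinite field is irreducible, for every field of coefficients. So $\St$ is a simple $\F_2[G]$-module.

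Choose $g\in G$ such that $D'$ and $gD'$ have disjoint supports. Then $D'+gD'$ is a non-zero element of $\St\otimes\Lambda$, which is a direct sum of copies of $\St$. The submodule generated by $D'+gD'$ therefore contains the image of an injective $G$-map $\St\to\St\otimes\Lambda$.

The image of $[0]+[\infty]$ under this map is non-zero, and it is fixed by all the maps $z\mapsto cz$ with $c\in K^\times$. Its support is finite, so it is contained in $\{0,\infty\}$. Its marks add up to zero, so it equals $\lambda[0]+\lambda[\infty]$ with $\lambda\neq0$. This proves Proposition \ref{quadratic}. \qed

\smallskip
Propositions \ref{criterion} and \ref{quadratic} give case (i) of Theorem \ref{general}.

\section{Bad points of degree $3$}

\subsection{The case of torsion group $\Z/7\Z$}
A cubic point has finite stabilizer in $G$, so the argument of Section 3 does not apply to it. We use maps of degree $2$ under which it splits into two cubic points. The following statement covers $\Z/7\Z$, and with Proposition \ref{criterion} it gives case (ii) of Theorem \ref{general}.

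\begin{prop}\label{cubic}
Let $D$ be a marked divisor whose support consists of one point of degree $3$ and a non-empty set of rational points. Then $D$ has an identity of degree $2$.
\end{prop}

\begin{proof}
We may assume that $\infty$ is in the support. Let $\lambda[\theta]$ be the cubic part, and put $L=K(\theta)$ and $V=K+K\theta$.

For every $\eta\in L\setminus K$ there is a unique $\gamma\in G$ with $\gamma(\eta)=\theta$. It exists because $1,\eta,\theta,\eta\theta$ are linearly dependent over $K$. It is unique because an element of $G$ that fixes $\theta$ fixes all three conjugates of $\theta$.

Choose $\alpha\in L^\times$ such that neither $\alpha$ nor $1/\alpha$ lies in $V$. Since $\dim L/V=1$, there is $c\in K^\times$ such that $\beta=c/\alpha$ satisfies $\alpha+\beta\in V$. The elements $1,\alpha,\beta$ form a basis of $L$. For $z\in K$ define $\gamma_z\in G$ by
\[
\gamma_z(z\alpha+\beta)=\theta.
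\]
The map $\gamma_1$ is affine, so $\gamma_1(\infty)=\infty$. If $\gamma_z(\infty)=\gamma_{z'}(\infty)$, then an affine map over $K$ sends $z\alpha+\beta$ to $z'\alpha+\beta$, and this forces $z=z'$. So $z\mapsto\gamma_z(\infty)$ is injective.

For $x,y\in K^\times$ consider the map of degree $2$
\[
\varphi_{x,y}(s)=\gamma_{x/y}\Bigl(\frac sy+\frac{cx}{s}\Bigr).
\]
The two solutions of $\varphi_{x,y}(s)=\theta$ are $x\alpha$ and $y\beta$. They are distinct. They are not conjugate over $K$, since the other conjugates of $x\alpha$ map to the other conjugates of $\theta$. With both residue fields identified with $L$, we get
\[
\varphi_{x,y}^*(\lambda[\theta])=\lambda[x\alpha]+\lambda[y\beta].
\]
Hence the cubic points cancel in
\[
D_1=\varphi_{1,1}^*D+\varphi_{x,1}^*D+\varphi_{1,y}^*D+\varphi_{x,y}^*D.
\]
The remaining points of $D_1$ lie over rational points, so they have degree at most $2$.

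The four maps send $0$ to $\infty$, $\gamma_x(\infty)$, $\gamma_{1/y}(\infty)$ and $\gamma_{x/y}(\infty)$. By injectivity we can choose $x,y$ such that the last three are outside the support of $D$. Then $0$ is in the support of $D_1$. By Proposition \ref{quadratic}, $D_1$ has an identity of degree $1$. Composing the maps gives an identity of degree $2$ for $D$.
\end{proof}

\subsection{The case of torsion group $\Z/9\Z$}\label{nine}
Here there is also a quadratic bad point, and a general map of degree $2$ would turn it into a quartic one. We use a map that is ramified over it.

With a point of order $3$ at the origin, Kubert's curve becomes
\[
E:\quad y^2+axy+by=x^3,\qquad a=t^3-3t^2+1,\quad b=t^3(t-1)^3.
\]
Its discriminant is $b^3(a^3-27b)=b^3q^3f$, where
\[
q(t)=t^2-t+1,\qquad f(t)=t^3-6t^2+3t+1.
\]
At a zero of $f$ we have $a^3=27b\neq0$, and the fibre is
\[
(2y+ax+b)^2=4\Bigl(x+\frac{a^2}{9}\Bigr)^2\Bigl(x+\frac{a^2}{36}\Bigr).
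\]
So over any $K$, every zero of $f$ has the mark $(1,-3)$ in $D_E$.

Put $g(s)=s^3-3s+1$, which is prime to $f$, and
\[
\iota(s)=\frac{s-2}{2s-1},\qquad \varphi(s)=\frac{s^2-4s+1}{2-2s-s^2}.
\]
Direct expansion gives
\begin{align*}
(2s-1)^3f(\iota(s))&=9\,g(s),\\
(2-2s-s^2)^3f(\varphi(s))&=9\,f(s)g(s),\\
(2-2s-s^2)^2q(\varphi(s))&=3\,q(s)^2.
\end{align*}
In $D_1=D_E+\iota^*D_E+\varphi^*D_E$, each zero of $fg$ occurs twice with the mark $(1,-3)$, so it cancels. By the third formula, all the remaining points have degree at most $2$. The point $0$ is bad, while $\iota(0)=2$ and $\varphi(0)=1/2$ are not. So $0$ is in the support of $D_1$. Proposition \ref{quadratic} applies to $D_1$, and $D_E$ has an identity of degree $2$.

\subsection{Proof of Theorem \ref{main}}
It is enough to treat the ten curves of subsection \ref{models}. Eight of them satisfy condition (i) of Theorem \ref{general} over every $K$. The curve for $\Z/7\Z$ satisfies (ii) if its cubic is irreducible over $K$, and (i) otherwise. For $\Z/9\Z$ we use subsection \ref{nine} and Proposition \ref{criterion}. The $j$-invariants are not constant, so the first assertion follows.

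Let $K=\Q$. By Mazur's theorem, the fibres for $\Z/7\Z$ and $\Z/9\Z$ have no further torsion. For the other groups, Mazur's theorem and Hilbert irreducibility show that the fibres with larger torsion lie over a thin set. Such a set has $O(X)$ elements of height at most $X$, see \cite[\S9.7]{Se}, so it can be discarded.

If $t$ has height at most $X$, then $E_t$ has height $\ll X^{12\chi}$, and each curve arises from boundedly many $t$. Since $\chi=2$ for $\Z/7\Z$ and $\chi=3$ for $\Z/9\Z$, we get $\gg H^{1/24}$ and $\gg H^{1/36}$ curves. For the other eight groups we get $\gg H^{1/(6\chi)}$ curves, and by Harron and Snowden \cite{HS} this is the order of magnitude of the total number. \qed

\section{Curves with high analytic rank}

\subsection{Raising the generic rank by one}\label{raise}
Let $T$ be $\Z/8\Z$ or $\Z/2\Z\times\Z/6\Z$, so that $\chi=2$. Let $E/\Q(u)$ be obtained from the model in subsection \ref{models} by a substitution of degree $n$. Suppose that $E$ has torsion group $T$ and rank at least $r$, where $r=1$ or $2$. Suppose also that its bad points have degree at most $2$ and that one of them is rational. We claim that
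\begin{equation}\label{count}
N_{T,r+1}(H)\gg H^{1/(12n)}.
\end{equation}

By Theorem \ref{general}, there are $\gg X^2$ values of $u$ of height at most $X$ with $W(E_u)=(-1)^{r+1}$. After discarding a thin set, the fibres have torsion group $T$ and, by Silverman's specialization theorem \cite{Si}, rank at least $r$.

The $p^\infty$-Selmer corank of such a fibre is at least $r$. It has the parity of $r+1$ by the $p$-parity theorem \cite{DD1}, so it is at least $r+1$. The analytic rank also has the parity of $r+1$. If it were smaller than $r+1$, it would be $r-1\le1$. By Gross--Zagier and Kolyvagin \cite{GZ}, \cite{Ko}, the rank would then be $r-1$, a contradiction. The fibres have height $\ll X^{24n}$, and \eqref{count} follows.

It remains to find families with bad points of small degree.

\subsection{The case of torsion group $\Z/8\Z$}
We use MacLeod's family of rank at least $1$, which is the twelfth entry in \cite[\S3]{DKP}. It is given by
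\[
t=\frac{28-6u}{u^2+28}.
\]
The points above $t=0,1,1/2,\infty$ have degree at most $2$, and $u=0$ is one of them. For the remaining bad points we have
\[
(u^2+28)^2(8t^2-8t+1)=(u^2+4u-28)(u^2+44u-28).
\]
This also shows that the discriminant is not a square, so the torsion group is $\Z/8\Z$. Now \eqref{count} with $n=2$ and $r=1$ gives the first bound of Theorem \ref{high}.

\subsection{The case of torsion group $\Z/2\Z\times\Z/6\Z$}
We use the third family of Dujella and Peral \cite{DP1}, in the form $U_8$ of \cite[\S4.3]{DP2}. It is obtained in two steps:
\[
t=\frac{w^2+12w-13}{w^2-9},\qquad w=\frac{5u^2-8u+96}{4(u^2-4)}.
\]
They prove that the rank is $1$ over $\Q(w)$ and $2$ over $\Q(u)$.

Over $\Q(w)$ the bad points are
\[
w=\pm3,\ \pm1,\ 2,\ -5,\ 7,\ -13,\ \tfrac13,\ \infty\qquad\text{and}\qquad w^2+6w-11=0.
\]
So \eqref{count} with $n=2$ and $r=1$ gives the second bound of Theorem \ref{high}.

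Over $\Q(u)$, the points above the ten rational values of $w$ have degree at most $2$, and $u=2$ is one of them. The quadratic point splits:
\[
16(u^2-4)^2(w^2+6w-11)=-(u^2+16u-16)(31u^2-224u-176).
\]
So \eqref{count} applies with $n=4$ and $r=2$. This gives the third bound and completes the proof of Theorem \ref{high}. \qed

\begin{rem}
The method needs the large automorphism group of $\PP^1$. It does not decide whether the root number varies in the rank $3$ families of \cite{DP1} and \cite{DKP}, whose bases have genus one. It also does not show that the two signs are equally frequent.
\end{rem}

\end{document}
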